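\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tPi}{\widetilde{\Pi}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dive}{div}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title{Non-planar Entire Minimizers in the Ginzburg-Landau Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
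We show that the Ginzburg-Landau energy for complex-valued maps on $\R^N$ has entire minimizers which are not two-dimensional, for every $N\geq 8$. The examples come from a symmetric solution on $\C^n$ whose zero set is the cone $z_1^2+\dots+z_n^2=0$. We treat two regimes: (i) for large $n$, this solution is the unique minimizer for its own boundary values on every bounded domain, and (ii) for every $n\geq 4$, there is an entire minimizer asymptotic to it.
\end{abstract}

\maketitle

\section{Introduction}

The Ginzburg-Landau theory describes a superfluid by a complex order parameter $u$, whose zeros are the vortices \cite{BBH}. After scaling, the energy of $u$ in a region $\Omega\subset\R^N$ and its Euler-Lagrange equation are
\begin{equation}\label{GL}
E[u;\Omega]:=\int_\Omega |\nabla u|^2+\frac12\left(1-|u|^2\right)^2,
\qquad -\Delta u=\left(1-|u|^2\right)u .
\end{equation}
A bounded map $u\in H^1_{\mathrm{loc}}(\R^N;\C)$ is an \emph{entire minimizer} if no compactly supported perturbation lowers its energy. Entire minimizers are the possible shapes of a ground state at the scale of the vortex core. At large scales, under a logarithmic energy bound, the vortices of minimizers concentrate on area-minimizing surfaces of codimension two \cite{LR,ABO}.

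In the plane, the only non-constant entire minimizer is the radial vortex of degree one, up to symmetries \cite{BMR,Sha,Mir,San}. Adding dummy variables gives minimizers in every dimension. We call a map \emph{planar} if, after a rotation, it depends on two coordinates only. The Bernstein problem for \eqref{GL} asks whether every entire minimizer is planar. In $\R^3$, Sandier and Shafrir \cite{SS} proved that an entire minimizer is constant if its asymptotic energy density is below that of a straight vortex line. Non-planar solutions with helical vortices were constructed in \cite{DPMR}, by a method which does not give minimality. To our knowledge, no non-planar entire minimizer was known in any dimension.

The scalar problem is much better understood. Entire minimizers of the Allen-Cahn energy are one-dimensional for $N\leq 7$ \cite{Sav}. Counterexamples were found for $N\geq 9$ in \cite{PKW} and for $N\geq 8$ in \cite{LWW}, and Lee and Sarnataro \cite{LS} recently proved that the saddle solution vanishing on the Simons cone is a minimizer in even dimensions $N\geq 8$. The scalar theory has the comparison principle at its disposal, and there is no such principle for complex-valued maps. The self-dual abelian Higgs model has a Bogomolny identity, which attaches minimizers to complex hypersurfaces \cite{Bra}. This is not available for \eqref{GL} either.

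We answer the Bernstein problem in the negative for all $N\geq 8$. On $\C^n=\R^{2n}$, let
\[
P(z):=z_1^2+\dots+z_n^2,\qquad \cC:=\{P=0\}.
\]
In Section~\ref{sec:H} we construct a solution $H=\rho\,P/|P|$ of \eqref{GL} whose zero set is the singular cone $\cC$. We call it the \emph{quadric vortex}. Our first result, proved in Section~\ref{sec:large}, concerns large dimensions.

\begin{main}\label{th:1}
There is $n_0$ with the following property. If $n\geq n_0$ and $\Omega\subset\C^n$ is open and bounded, then $H$ is the unique minimizer of $E[\,\cdot\,;\Omega]$ in $H+H^1_0(\Omega;\C)$. Moreover, every $u$ in this class with $|u|\leq1$ satisfies
\[
E[u;\Omega]-E[H;\Omega]\geq\frac{n^2}{2}\int_\Omega\frac{|u-H|^2}{|z|^2}.
\]
\end{main}

This is a codimension-two counterpart of the minimality of the saddle solution. In Section~\ref{sec:eight} we reach real dimension eight, where we no longer identify the minimizer exactly.

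\begin{main}\label{th:2}
For every $n\geq4$ there is an entire minimizer $u\colon\C^n\to\C$ with
\[
\int_{\C^n}\frac{|u-H|^2}{|z|^2}<\infty .
\]
As $L\to\infty$, the maps $u(L\,\cdot)$ converge to $P/|P|$ locally uniformly on $\C^n\setminus\cC$, and their zero sets converge to $\cC$ locally in the Hausdorff sense. The map $u$ is not constant along any direction. In particular, non-planar entire minimizers exist on $\R^N$ for every $N\geq8$.
\end{main}

We take our strategy from the work of Canevari, Ramaswamy and Majumdar \cite{CRM} on the radial hedgehog in a nematic shell. They expand the energy exactly about the symmetric solution, bound its profile by an explicit barrier, and control the quadratic terms by a Hardy decomposition (see also \cite{INSZ1,INSZ2}). When positivity of the second variation is not enough, they strengthen its lower bound until it absorbs the remaining nonlinear terms. On a shell, the profile stays away from zero. Our profile vanishes on a set of codimension two, and there is no Hardy inequality for the inverse square of the distance to such a set.

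We overcome this by subtracting from the expansion an average of the corresponding expansions for the planar vortex, taken over a family of curved two-dimensional slices. The slices are chosen so that one derivative is left unused. That derivative satisfies a Hardy inequality with constant $(n-3)^2$, while the errors are of order $n$. This proves Theorem~\ref{th:1}. For $n=4$ the errors are not small, and we absorb them by an improved lower bound for the planar vortex, Proposition~\ref{prop:planar}.

Some of these ingredients have precedents. Averaging over slices was used for $p$-harmonic maps by Coron and Gulliver \cite{CG}, and we bend our slices as in Lawlor's criterion for area-minimizing cones \cite{Law}. Comparison with the entire planar vortex is the basis of the recent proof, by Chen, Liu, Wei and Yang \cite{CLWY}, that the radial vortex minimizes the energy in a disc. See also Ignat and Nguyen \cite{IN} for balls of every dimension.

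\section{Preliminaries}\label{sec:prelim}

We write $a\cdot b:=\mathrm{Re}(\bar ab)$ for $a,b\in\C$, and $\br{\tau}:=(1+\tau^2)^{1/2}$. Unless otherwise stated, $C$ denotes an absolute constant; in particular, it does not depend on $n$.

The planar vortex is $U(\zeta):=F(\tau)\,\zeta/\tau$, where $\zeta\in\C$ and $\tau=|\zeta|$. With a dot denoting $\tau\,\mathrm{d}/\mathrm{d}\tau$, its profile solves
\begin{equation}\label{ode}
\ddot F=(1-G)F,\qquad G:=\tau^2(1-F^2),\qquad F(0)=0,\quad F(\infty)=1 .
\end{equation}
The function $F$ is smooth with $F'>0$ on $[0,\infty)$. As $\tau\to\infty$, we have $F=1-\frac12\tau^{-2}+O(\tau^{-4})$ and $F'=\tau^{-3}+O(\tau^{-5})$; see \cite{CEQ,HH}. Since $\dot G=2G-2\tau^2F\dot F$, it follows that
\begin{equation}\label{Fbounds}
\dot F+|\ddot F|\leq CF(1-F^2),\qquad (1-F^2)+|G-1|+|\dot G|\leq C\br{\tau}^{-2}.
\end{equation}
We use two known theorems about $U$.

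\begin{theorem}[\cite{BMR,Sha,Mir,San}]\label{th:class}
The entire minimizers on $\R^2$ are exactly the constants of modulus one and the maps obtained from $U$ by translation, complex conjugation and multiplication by a constant of modulus one.
\end{theorem}

\begin{theorem}[\cite{PFK}]\label{th:nondeg}
The form $\int_\C|\nabla\phi|^2-(1-F^2)|\phi|^2+2(U\cdot\phi)^2$ is non-negative on the space where its three terms are integrable. It vanishes only on real linear combinations of $\partial_1U$ and $\partial_2U$.
\end{theorem}

If $u_0$ solves \eqref{GL} and $v$ has compact support, the linear terms cancel in the energy difference, and we get
\begin{equation}\label{expansion}
E[u_0+v]-E[u_0]=\int|\nabla v|^2-(1-|u_0|^2)|v|^2+\frac12\left(2u_0\cdot v+|v|^2\right)^2 .
\end{equation}
Let $\cE_0[v]$ denote the right-hand side when $u_0=U$. By Theorem~\ref{th:class} and density, $\cE_0\geq0$ on $H^1(\C;\C)$.

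\begin{lemma}\label{lem:strict}
Let $m\geq0$ and $\phi\in H^1(\C;\C)\setminus\{0\}$, with $m\phi$ bounded. Then
\[
\int_\C|\nabla\phi|^2-(1-F^2)|\phi|^2+\frac12\left(2U\cdot\phi+m|\phi|^2\right)^2>0 .
\]
\end{lemma}

\begin{proof}
For $a\in\C\setminus\{0\}$, both $U(\cdot+a)-U$ and the derivative of $U$ along $a$ equal $iU\,\mathrm{Im}(a/\zeta)+O(\tau^{-2})$ at infinity, so neither is in $L^2$. For $m=0$ the claim then follows from Theorem~\ref{th:nondeg}. For $m>0$ the integral is $m^{-2}\cE_0[m\phi]$. If it vanished, $U+m\phi$ would be an entire minimizer. But the only map in Theorem~\ref{th:class} which differs from $U$ by an $L^2$ function is $U$ itself.
\end{proof}

From now on $n\geq4$. On $\C^n$ we use the functions
\[
R:=|z|^2,\qquad p:=|P|,\qquad q:=\sqrt{R^2-p^2},\qquad t:=\frac{p}{2\sqrt R}.
\]
Near the cone, $t$ is approximately the distance to $\cC$. Away from $\cC$, the functions $\log p$ and $\Theta:=\arg P$ are harmonic, $|\nabla\Theta|^2=t^{-2}$, and $\nabla\Theta$ is orthogonal to $\nabla p$ and $\nabla R$. Direct differentiation gives $\Delta R=4n$, $\nabla R\cdot\nabla p=4p$ and
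\begin{equation}\label{pq}
|\nabla R|^2=|\nabla p|^2=|\nabla q|^2=4R,\qquad \nabla p\cdot\nabla q=0,\qquad q\Delta q=4(n-2)R .
\end{equation}

Let $\Gamma:=\{e^{i\alpha}O:\alpha\in\R,\ O\in O(n)\}$, with Haar probability measure $\mathrm{d}g$. For $g\in\Gamma$ we have $P(gz)=\omega(g)P(z)$, where $|\omega(g)|=1$. The Gram matrix of $\mathrm{Re}\,z$ and $\mathrm{Im}\,z$ has entries $(R\pm\mathrm{Re}P)/2$ and $\mathrm{Im}P/2$, and determinant $q^2/4$. Hence the orbits of $\Gamma$ are the level sets of $(p,q)$. By Wishart's formula, the image of Lebesgue measure under the Gram map has density proportional to $\det^{(n-3)/2}$. Therefore, for $\Gamma$-invariant $f\geq0$ and some $c_n>0$,
\begin{equation}\label{measure}
\int_{\C^n}f=c_n\int_0^\infty\!\!\int_0^\infty f\,\frac{p\,q^{n-2}}{R}\dd p\dd q .
\end{equation}

\section{The Quadric Vortex Solution}\label{sec:H}

\begin{proposition}\label{prop:H}
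There is a smooth solution $H=\rho\,P/|P|$ of \eqref{GL} on $\C^n$ with zero set $\cC$, such that $\rho$ is $\Gamma$-invariant, $0\leq\rho\leq1$, and
\begin{equation}\label{rho}
|\rho-F(t)|\leq\frac{Cn}{R},\qquad F(t)-\rho\leq Cn^2W,\qquad\text{where }\ W:=\frac1{R\br t^2}.
\end{equation}
\end{proposition}

\begin{proof}
For invariant $\rho$, the equation on $\C^n\setminus\cC$ reduces to
\[
\cN[\rho]:=\Delta\rho-t^{-2}\rho+\rho(1-\rho^2)=0 .
\]
For $a\geq0$ put $S:=R+a$ and $t_a:=p/(2\sqrt S)$. Then
\[
|\nabla\log t_a|^2=\frac1{t^2}-\frac4S+\frac R{S^2},\qquad \Delta\log t_a=-\frac{2n}S+\frac{2R}{S^2}.
\]
Using \eqref{ode}, with $F$ and its derivatives evaluated at $t_a$, we find
\begin{equation}\label{residual}
S\,\cN[F(t_a)]=aF(1-F^2)-\Big(4-\frac RS\Big)\ddot F-\Big(2n-\frac{2R}S\Big)\dot F .
\end{equation}
By \eqref{Fbounds}, $F(t_a)$ is a subsolution for $a=Cn$ with $C$ large. We fix this value of $a$.

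Next let $\psi:=1+a'/R$ with $a'>0$. Then $\Delta\psi\leq0$, $\nabla\psi\cdot\nabla t\leq0$ and $\psi^2-1\geq2a'/R$. Formula \eqref{residual} with $a=0$ gives
\[
\cN[\psi F(t)]\leq\psi\,\cN[F(t)]-\psi(\psi^2-1)F^3\leq\frac{\psi F}{R}\left(3(G-1)-2a'F^2\right).
\]
The function $G$ is bounded, and $G\leq1$ on $[0,1]$. So $\psi F(t)$ is a supersolution for a suitable absolute constant $a'$. The constant $1$ is a supersolution as well.

Exhaust $\C^n\setminus\cC$ by smooth, bounded, invariant open sets. On each of them, monotone iteration starting from $F(t_a)$ gives an invariant solution. In the limit we obtain a solution $\rho$ with
\[
F(t_a)\leq\rho\leq\min\{1,\psi F(t)\}.
\]
The set $\cC$ is polar, and $H$ and $\Delta H$ are bounded off $\cC$. Hence $H$ extends to a smooth solution on $\C^n$. The barriers show that its zero set is $\cC$. Finally,
\[
F(t)-F(t_a)\leq C\br{t_a}^{-2}\log\frac t{t_a}\leq\frac{Ca}{R\br{t_a}^2},
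\]
and $\br t^2\leq(1+a/4)\br{t_a}^2$ because $t^2-t_a^2\leq a/4$. This proves \eqref{rho}.
\end{proof}

\subsection{A Family of Slices}

Set $d:=n-1\geq3$ and $\epsilon:=\min\{1,d^2/72\}\in[1/8,1]$. Where $q>0$, we define
\[
h:=\frac{q^2}{q^2+\epsilon p^2},\qquad\delta:=1-h,\qquad\lambda:=q\,h^{1/d},\qquad\tau:=\frac p{2\sqrt\lambda}.
\]
We have $\partial_q\lambda=(1+2\delta/d)\lambda/q$ and $\partial_p\lambda=-2\delta\lambda/(dp)$. For fixed $p$, the map $q\mapsto\lambda$ is an increasing bijection of $(0,\infty)$. So each level curve of $\lambda$ is a graph $q=Q_\lambda(p)$, where $Q_\lambda$ is a smooth positive function of $p^2$. Its slope $\kappa$, and two further weights that we need, are
\[
\kappa=\frac{2\delta q}{(d+2\delta)p},\qquad\mu:=\frac{\lambda^{d-1}\partial_q\lambda}{q^{d-1}}=h\Big(1+\frac{2\delta}d\Big),\qquad J:=\frac{\mu R}\lambda=\frac{\mu\tau^2}{t^2}.
\]

\begin{lemma}\label{lem:weights}
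The following relations hold:
\begin{gather}
h\leq\mu\leq2h,\qquad\kappa^2\leq\frac\delta{18},\qquad\mu(1+\kappa^2)\leq1-\frac\delta4,\label{w1}\\
\frac1{2R}\leq\frac\delta{t^2}\leq\min\Big\{\frac4R,\ \frac{(n-3)^2R}{2q^2}\Big\},\qquad\frac\delta4\leq\frac{\tau^2}{\lambda+\tau^2}\leq2\delta,\label{w2}\\
\frac R\lambda=h^{-\frac12-\frac1d}\Big(h+\frac\delta\epsilon\Big)^{\frac12},\qquad0\leq\log\frac\tau t\leq\frac{C\delta}h,\qquad h\leq J\leq(1+C\delta)h^{\frac16}.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
We use $p^2/q^2=\delta/(\epsilon h)$ throughout. It gives $\kappa^2\leq4\epsilon h\delta/d^2\leq\delta/18$. Also $\mu\leq(1-\delta)(1+2\delta/3)\leq1-\delta/3$, and \eqref{w1} follows.

Next, $\delta/t^2=4\epsilon R/(q^2+\epsilon p^2)$ and $4\epsilon\leq d^2/18\leq(d-2)^2/2$. This gives the first part of \eqref{w2}. For the second part, $\tau^2/(\lambda+\tau^2)=\delta/(4\epsilon h^{1+2/d}+\delta)$. The last denominator is at most $4$ and at least $h^2/2+\delta\geq1/2$.

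The identity in \eqref{w3} follows from $R^2/q^2=1+\delta/(\epsilon h)$. It implies the other two statements, since $\tau^2/t^2=R/\lambda\geq1$ and $\log(1/h)\leq\delta/h$.
\end{proof}

We identify $\C^4\subset\C^n$ isometrically with the complex $2\times2$ matrices by
\[
z\mapsto\frac1{\sqrt2}\begin{pmatrix}z_1+iz_2&z_3+iz_4\\-z_3+iz_4&z_1-iz_2\end{pmatrix},
\]
so that $P=2\det$. Multiplication on either side by a unitary matrix is a unitary map which multiplies $P$ by a constant. It is therefore the restriction of an element of $\Gamma$.

Given $\lambda>0$ and $\zeta\in\C$, put $w=pe^{i\theta}:=2\sqrt\lambda\,\zeta$, $q:=Q_\lambda(p)$, $R:=\sqrt{p^2+q^2}$ and
\[
\Phi_\lambda(\zeta):=\frac1{2\sqrt R}\begin{pmatrix}q+R&w\\q-R&w\end{pmatrix}.
\]
The map $\Phi_\lambda$ is smooth and proper, with $P(\Phi_\lambda)=w$ and $|\Phi_\lambda|^2=R$. So the notation is consistent: at the point $\Phi_\lambda(\zeta)$, the functions $p,q,\lambda$ take the indicated values, and $\tau=|\zeta|$. The slices of $v\in C_c^\infty(\C^n;\C)$ are
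\[
v_{g,\lambda}(\zeta):=\omega(g)^{-1}\,v\big(g\Phi_\lambda(\zeta)\big),\qquad g\in\Gamma,\ \lambda>0 .
\]
We write $\nu:=\nabla\lambda/|\nabla\lambda|$, and $\nabla^T$ for the part of the gradient orthogonal to $\nu$.

\begin{lemma}\label{lem:slices}
Let $\mathrm{d}\Sigma:=c_n'\lambda^{d-1}\dd\lambda\dd g$, with a suitable constant $c_n'>0$. For every Borel function $f\geq0$, and every invariant Borel function $m\geq0$,
\begin{align}
\int\!\!\int_\C f(g\Phi_\lambda)\dd\zeta\dd\Sigma&=\int_{\C^n}Jf,\label{s1}\\
\int\!\!\int_\C m(\Phi_\lambda)\,|\nabla v_{g,\lambda}|^2\dd\zeta\dd\Sigma&\leq\int_{\C^n}m\Big(1-\frac\delta4\Big)|\nabla^Tv|^2.\label{s2}
\end{align}
\end{lemma}

\begin{proof}
The area element is $\mathrm{d}\zeta=p\dd p\dd\theta/(4\lambda)$, and $\lambda^{d-1}\dd\lambda=\mu q^{n-2}\dd q$ for fixed $p$. So \eqref{s1} is \eqref{measure}, applied to $J$ times the average of $f$ over $\Gamma$.

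To prove \eqref{s2}, let $\zeta\neq0$ and write $q+ip=Re^{2i\vartheta}$ with $0<\vartheta<\pi/4$. Then $\Phi_\lambda=\Lambda T$, where
\[
\Lambda:=\sqrt R\,\diag(\cos\vartheta,\sin\vartheta),\qquad
T:=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix}\diag(1,e^{i\theta}).
\]
Let a prime denote $\mathrm{d}/\mathrm{d}p$ at fixed $\lambda$. We compute
\begin{align*}
X&:=(\partial_p\Phi_\lambda)T^{-1}=\Lambda'+\vartheta'\Lambda\begin{pmatrix}0&1\\-1&0\end{pmatrix},\\
Y&:=\frac1p(\partial_\theta\Phi_\lambda)T^{-1}=\frac i{2\sqrt R}\begin{pmatrix}\sin\vartheta&\cos\vartheta\\\sin\vartheta&\cos\vartheta\end{pmatrix}.
\end{align*}
Split these into diagonal and off-diagonal parts, $X=X_1+X_2$ and $Y=Y_1+Y_2$. Then
\[
|X_2|^2=R\vartheta'^2\leq|X_1|^2=\big|(\sqrt{q+ip}\,)'\big|^2=\frac{1+\kappa^2}{4R},\qquad|Y_1|^2=|Y_2|^2=\frac1{4R}.
\]

Consider the non-negative real quadratic form $B(Z):=\int_\Gamma|\mathrm{d}v_{g\Lambda}(gZ)|^2\dd g$ on $\C^n$. By the invariance of Haar measure,
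\[
\int_\Gamma|\nabla v_{g,\lambda}(\zeta)|^2\dd g=4\lambda\big(B(X)+B(Y)\big).
\]
The form $B$ is invariant under the elements of $\Gamma$ which fix $\Lambda$. Conjugation by $\diag(1,-1)$ shows that $B(X)=B(X_1)+B(X_2)$, and likewise for $Y$. Conjugation by $\diag(1,i)$ sends an off-diagonal matrix $Z$ to an off-diagonal matrix which is orthogonal to $Z$ and has the same norm. Hence $B(Z)$ is at most $|Z|^2/2$ times the trace of $B$ on the off-diagonal matrices.

At the point $\Lambda$, the vectors $\nabla R$ and $\nabla p$ are real diagonal matrices, and so is $\nu$. The matrix $X_1$ is real diagonal and tangent to the level set of $\lambda$, while $Y_1$ is imaginary diagonal. So $\nu$, $X_1$, $Y_1$ and the space of off-diagonal matrices are mutually orthogonal. It follows that
\[
B(X)+B(Y)\leq\frac{1+\kappa^2}{4R}\big(\operatorname{tr}B-B(\nu)\big)=\frac{1+\kappa^2}{4R}\int_\Gamma|\nabla^Tv|^2(g\Phi_\lambda)\dd g .
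\]
Now apply \eqref{s1} to $f=m\lambda R^{-1}(1+\kappa^2)|\nabla^Tv|^2$ and use \eqref{w1}.
\end{proof}

\subsection{Energy Expansion}

Let $v\in C_c^\infty(\C^n;\C)$, and let $\cE[v]$ be the right-hand side of \eqref{expansion} for $u_0=H$. We compare $H$ with $\widetilde H:=F(\tau)P/|P|$, all of whose slices are equal to $U$. Set
\begin{gather*}
\Pi:=2H\cdot v+|v|^2,\qquad\tPi:=2\widetilde H\cdot v+|v|^2,\qquad V:=1-\rho^2-J\big(1-F(\tau)^2\big),\\
\cS[v]:=\int\cE_0[v_{g,\lambda}]\dd\Sigma,\qquad\cD[v]:=\int_{\C^n}|\partial_\nu v|^2+\frac\delta4|\nabla^Tv|^2 .
\end{gather*}
Lemma~\ref{lem:slices}, applied to the three terms of $\cE_0$, gives our basic inequality
\begin{equation}\label{basic}
\cE[v]\geq\cS[v]+\cD[v]-\int_{\C^n}V|v|^2+\frac12\int_{\C^n}\big(\Pi^2-J\tPi^2\big).
\end{equation}
Here $\cS[v]\geq0$, by the minimality of the planar vortex.

\section{On the Minimality of the Quadric Vortex when $n$ is Large}\label{sec:large}

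We first bound $\cD$ from below, and then estimate the last two integrals in \eqref{basic}. Both lemmas hold for all $n\geq4$.

\begin{lemma}\label{lem:hardy}
For $v\in C_c^\infty(\C^n;\C)$,
\[
(n-3)^2\int\frac{|v|^2}R\leq(n-3)^2\int\frac R{q^2}|v|^2\leq\frac{11}9\,\cD[v].
\]
\end{lemma}

\begin{proof}
The first inequality holds because $q\leq R$. The set $\{q=0\}$ has codimension $n-1\geq3$, and hence zero capacity. So we may assume that $v$ vanishes near it. Let $e:=\nabla q/|\nabla q|$, and make the Hardy decomposition $v=q^{-(n-3)/2}\phi$. By \eqref{pq}, $\dive(\nabla q/q)=4(n-3)R/q^2$. An integration by parts then gives
\[
\int|\partial_ev|^2=\int q^{3-n}|\partial_e\phi|^2+(n-3)^2\int\frac R{q^2}|v|^2 .
\]
Since $\nu$ is parallel to $\nabla q-\kappa\nabla p$, we have $|\partial_ev|\leq|\partial_\nu v|+\kappa|\nabla^Tv|$. By the Cauchy-Schwarz inequality,
\[
|\partial_ev|^2\leq\Big(1+\frac{4\kappa^2}\delta\Big)\Big(|\partial_\nu v|^2+\frac\delta4|\nabla^Tv|^2\Big).
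\]
The first factor is at most $11/9$, by \eqref{w1}.
\end{proof}

\begin{lemma}\label{lem:errors}
If $|v|\leq2$, then almost everywhere
\begin{alignat}{2}
V&\leq\frac{Cn}R,&\qquad\Pi^2&\geq\tPi^2-\frac{Cn}R|v|^2,\label{e1}\\
V&\leq\frac{(n-3)^2R}{2q^2}+Cn^2W,&\qquad\Pi^2&\geq\frac{\tPi^2}{1+\delta}-Cn^2W|v|^2.\label{e2}
\end{alignat}
\end{lemma}

\begin{proof}
Since $J=\mu\tau^2/t^2$, we can write
\[
V=\big(F(t)^2-\rho^2\big)+\frac{(1-\mu)G(t)}{t^2}+\mu\,\frac{G(t)-G(\tau)}{t^2}.
\]
The first term is controlled by \eqref{rho}. By \eqref{Fbounds}, \eqref{w1} and \eqref{w2}, the second is at most $\delta t^{-2}(1+C\br t^{-2})\leq\delta t^{-2}+CW$. By \eqref{w3}, the third is at most
\[
C\mu\,t^{-2}\br t^{-2}\log(\tau/t)\leq C\delta\,t^{-2}\br t^{-2}\leq CW .
\]
Both bounds on $V$ now follow from \eqref{w2}.

In the same way, $0\leq F(\tau)-F(t)\leq C\br t^{-2}\min\{1,\delta/h\}\leq C\delta t^{-2}\leq C/R$. Together with \eqref{rho}, this gives $|\Pi-\tPi|\leq Cn|v|/R$. As $|\tPi|\leq4|v|$, the second inequality in \eqref{e1} follows. It implies the second inequality in \eqref{e2} where $t\leq1$. Where $t\geq1$, we use
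\[
\Pi^2\geq\frac{\tPi^2}{1+\delta}-\frac{(\Pi-\tPi)^2}\delta\qquad\text{and}\qquad\frac1\delta\leq\frac{2R}{t^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Let $n\geq10$, so that $\epsilon=1$. By \eqref{w3},
\[
J=\Big(1+\frac{2\delta}d\Big)(1-\delta)^{\frac12-\frac1d}\leq\exp\Big(\frac{3\delta}d-\frac\delta2\Big)\leq1 .
\]
Hence \eqref{basic}, \eqref{e1} and Lemma~\ref{lem:hardy} give
\[
\cE[v]\geq\Big(\frac9{11}(n-3)^2-Cn\Big)\int\frac{|v|^2}{|z|^2}
\]
for $v\in C_c^\infty$ with $|v|\leq2$. For large $n$, the coefficient is at least $n^2/2$. By mollification, the inequality holds for $v=u-H$ whenever $u\in H+H_0^1(\Omega;\C)$ and $|u|\leq1$. For any other competitor, projection onto the closed unit disc keeps the boundary values and strictly lowers the energy. The theorem follows.
\end{proof}

\section{Non-planar Minimizers in Dimension Eight and Above}\label{sec:eight}

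For small $n$ there are two new difficulties. The errors near the cone need not be dominated by the Hardy term. Also, $J$ can exceed $1$, so the slices may use more potential energy than is available. The next proposition deals with both. It rests on two logarithmic divergences: translating a vortex is not an $L^2$ perturbation, and a vortex has infinite Dirichlet energy but finite potential energy.

\begin{proposition}\label{prop:planar}
Let $0<\eta\leq1\leq K$. There is $\lambda_0\geq1$ such that, for all $\lambda\geq\lambda_0$ and $v\in C_c^\infty(\C;\C)$,
\[
\cE_0[v]+\eta\int_\C\Big(\chi|\nabla v|^2+\frac{|v|^2}{\lambda+\tau^2}\Big)\geq\frac12\int_\C\frac{K\chi}{1+K\chi}\,\Pi_0^2+\frac K\lambda\int_{B_K}|v|^2 .
\]
Here $\tau=|\zeta|$, $\chi:=\tau^2/(\lambda+\tau^2)$ and $\Pi_0:=2U\cdot v+|v|^2$.
\end{proposition}

\begin{proof}
In this proof, $C$ may depend on $K$. Suppose that the inequality fails along a sequence $\lambda=\lambda_j\to\infty$. We often omit the index $j$. For sufficiently small $\gamma=\gamma_j>0$, chosen with $\gamma_j\to0$, the functional
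\[
\cJ[v]:=\int_\C A|\nabla v|^2+c|v|^2+\frac b2\,\Pi_0^2
\]
takes a negative value, where
\[
A:=1+\eta\chi,\qquad b:=\frac1{1+K\chi},\qquad c:=\gamma-(1-F^2)+\frac\eta{\lambda+\tau^2}-\frac K\lambda\mathbf 1_{B_K}.
\]

\begin{step}[Minimizers of $\cJ$]
We have $c\geq\gamma/2$ outside a disc, and on that disc the quartic term dominates. So $\cJ$ is coercive and weakly lower semicontinuous on $H^1(\C;\C)$. Let $v=v_j$ be a minimizer and put $u:=U+v$. Then $\cJ[v]<0$ and
\begin{equation}\label{EL}
\dive(A\nabla v)=cv+b\,\Pi_0\,u .
\end{equation}
There is $M_0$, independent of $j$, such that $(cv+b\Pi_0u)\cdot v>0$ where $|v|\geq M_0$. Testing with $(1-M_0/|v|)_+v$ shows that $|v|\leq M_0$. In particular $|\Pi_0|\leq C|v|$, and by elliptic regularity the $v_j$ are bounded in $C^{1,1/2}(\C)$.

Let $|\zeta_j|\to\infty$, and translate by $\zeta_j$. Along a subsequence, $U$ converges locally to a constant of modulus one and $c$ converges to zero. The coefficients $A$ and $b$ converge to constants, because $|\nabla\chi|\leq\lambda^{-1/2}$. Therefore $u_j(\zeta_j+\cdot)$ subconverges in $C^1_{\mathrm{loc}}$ to a map $u_\infty$ which minimizes
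\[
\int|\nabla u|^2+\frac{\alpha^2}2(1-|u|^2)^2,\qquad\text{for some }\ \alpha^2\in\Big[\frac1{2(1+K)},1\Big],
\]
under compactly supported perturbations. The translates of $\Pi_0$ and $\nabla v$ converge to $|u_\infty|^2-1$ and $\nabla u_\infty$. By Theorem~\ref{th:class}, $u_\infty$ is either a constant of modulus one or, up to symmetries, $U(\alpha\,\cdot)$.
\end{step}

\begin{step}[Distant vortices]
Fix $\sigma\in(0,1)$ and let $Z:=\{\tau\geq L,\ |\Pi_0|\geq\sigma\}$. We claim that, for all sufficiently large $L$ and $j$,
\begin{equation}\label{bad}
\int_Z\chi\leq\sigma\int_\C\chi|\nabla v|^2 .
\end{equation}
There is $\ell_0$ such that, for each limit $u_\infty$ in Step~1, the set $\{1-|u_\infty|^2\geq\sigma\}$ has diameter less than $\ell_0$. Put $M:=9\pi\ell_0^2/\sigma$. Since $\int|\nabla U|^2=\infty$, there is $\ell>\ell_0$, independent of $u_\infty$, such that $\int_{B_\ell(\zeta)}|\nabla u_\infty|^2>M$ for every $\zeta$ in this set. It follows that, for large $L$ and $j$, every $\zeta\in Z$ satisfies
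\[
Z\cap B_{2\ell}(\zeta)\subset B_{\ell_0}(\zeta)\qquad\text{and}\qquad\int_{B_\ell(\zeta)}|\nabla v|^2\geq M .
\]
Indeed, a sequence of exceptions with $j\to\infty$ and $|\zeta_j|\to\infty$ would contradict Step~1.

We may assume that $L\geq2\ell$. Take a maximal set of points $\xi_i\in Z$ with mutual distances at least $2\ell$. The discs $B_{\ell_0}(\xi_i)$ cover $Z$. The discs $B_\ell(\xi_i)$ are disjoint, and on each of them $\chi$ varies by a factor of at most $9$. Hence $\int_Z\chi\leq9\pi\ell_0^2M^{-1}\int\chi|\nabla v|^2$, which is \eqref{bad}.
\end{step}

\begin{step}[The potential term is small]
Define
\[
I:=\int_\C\chi|\nabla v|^2+\frac{|v|^2}{\lambda+\tau^2}+\gamma|v|^2,\qquad\beta:=\frac{|\nabla v|}{\br\tau}+\frac{|v|}{\br\tau^2}+\gamma|v| .
\]
We start from the identity
\[
\Delta\Pi_0=2u\cdot\Delta v+2|\nabla v|^2+4\nabla U\cdot\nabla v+2v\cdot\Delta U
\]
and substitute \eqref{EL} and $|u|^2=1-(1-F^2)+\Pi_0$. We have $|\nabla U|+|\nabla A|\leq C\br\tau^{-1}$ and $|\Delta U|+|c-\gamma|\leq C\br\tau^{-2}$. Therefore
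\[
\Big|{-\Delta\Pi_0}+\frac{2b}A\Pi_0\Big|\leq C\big(|\nabla v|^2+\Pi_0^2+\beta\big).
\]
Multiply by $\chi\Pi_0\in H^1(\C)$ and integrate by parts. Using $\Delta\chi\leq4\chi/\tau^2$ and Young's inequality, we obtain
\[
\int\chi\Pi_0^2\leq C\int\chi\Big(|\Pi_0|\big(|\nabla v|^2+\Pi_0^2\big)+\beta^2+\frac{\Pi_0^2}{\tau^2}\Big).
\]

Take $L\geq\max\{K,\sigma^{-1/2}\}$ as in Step~2, and let $j$ be so large that \eqref{bad} holds and $\gamma\leq\sigma$. Consider first the region $\tau\geq L$. In the first term, we use \eqref{bad} and the $C^1$ bound on $Z$, and $|\Pi_0|<\sigma$ off $Z$. The other two terms carry a factor $L^{-2}$ or $\gamma$. So this region contributes at most $C\sigma(I+\int\chi\Pi_0^2)$. On $B_L$ we use $\chi\leq\tau^2/\lambda$ and the Caccioppoli inequality for \eqref{EL}. Altogether,
\[
\int\chi\Pi_0^2\leq C\sigma\Big(I+\int\chi\Pi_0^2\Big)+\frac{C_L}\lambda\,m_j^2,\qquad m_j:=\|v_j\|_{L^2(B_{2L})},
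\]
where $C$ does not depend on $\sigma$ or $L$. On the other hand,
\[
0>\cJ[v]\geq\cE_0[v]+\eta I-\frac K2\int\chi\Pi_0^2-\frac K\lambda m_j^2 .
\]
We now fix $\sigma$ small in terms of $\eta$ and $K$, which also fixes $L$. Then, for large $j$ and some $C'$ independent of $j$,
\begin{equation}\label{small}
\cE_0[v_j]+\frac\eta2I<\frac{C'}{\lambda_j}\,m_j^2 .
\end{equation}
\end{step}

\begin{step}[Conclusion]
The numbers $m_j$ are bounded, and they are positive by \eqref{small}. We may assume that $m_j\to m\geq0$. Put $\phi_j:=v_j/m_j$. Since $\cE_0\geq0$, \eqref{small} shows that
\begin{gather}
\sup_j\int\frac{\lambda_j}{\lambda_j+\tau^2}|\phi_j|^2<\infty,\label{mass}\\
\int|\nabla\phi_j|^2-(1-F^2)|\phi_j|^2+\frac12\big(2U\cdot\phi_j+m_j|\phi_j|^2\big)^2\to0 .\label{zero}
\end{gather}
By \eqref{mass} and \eqref{Fbounds}, the integrals $\int(1-F^2)|\phi_j|^2$ are bounded, and their parts over $\{\tau>s\}$ are $O(s^{-2}+\lambda_j^{-1})$. So $\nabla\phi_j$ is bounded in $L^2$, by \eqref{zero}. A subsequence converges weakly in $H^1_{\mathrm{loc}}$, strongly in $L^2_{\mathrm{loc}}$ and almost everywhere to some $\phi$ with $\|\phi\|_{L^2(B_{2L})}=1$. By \eqref{mass} and Fatou's lemma, $\phi\in H^1(\C;\C)$. Also $|m\phi|\leq M_0$.

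In \eqref{zero}, the negative term converges and the other two are lower semicontinuous. So the integral in Lemma~\ref{lem:strict} is non-positive for $\phi$, which is a contradiction.\qedhere
\end{step}
\end{proof}

We can now show that $H$ is minimizing up to an error which does not depend on the domain.

\begin{proposition}\label{prop:almost}
For each $n\geq4$ there is a constant $C_n$ such that
\[
\cE[v]\geq\frac16\,\cD[v]-C_n
\]
for all compactly supported $v\in H^1(\C^n;\C)$ with $|v|\leq2$.
\end{proposition}

\begin{proof}
By mollification, we may take $v$ smooth. From \eqref{basic}, \eqref{e2} and Lemma~\ref{lem:hardy}, with $C_1:=Cn^2$,
\begin{equation}\label{a1}
\cE[v]\geq\cS[v]+\frac13\cD[v]-C_1\int W|v|^2-\frac12\int\Big(J-\frac1{1+\delta}\Big)\tPi^2 .
\end{equation}
Lemma~\ref{lem:hardy} also gives $\int|v|^2/R\leq2\cD[v]$. With $L:=\sqrt{24C_1}$, we get
\begin{equation}\label{a2}
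C_1\int_{\{t\geq L\}}W|v|^2\leq\frac1{12}\cD[v].
\end{equation}

Regard $\chi=\tau^2/(\lambda+\tau^2)$ as a function on $\C^n$. By \eqref{w2} and \eqref{w3}, we can choose $K\geq\max\{1,2L,2C_1\}$ such that $J(1+\delta)\leq1+K\chi$. Equivalently,
\begin{equation}\label{a3}
J-\frac1{1+\delta}\leq J\,\frac{K\chi}{1+K\chi}.
\end{equation}
Let $\lambda_0$ be given by Proposition~\ref{prop:planar} for this $K$ and $\eta=1/288$. We have $\chi\leq2\delta$ and $J/(\lambda+\tau^2)=\mu\chi/t^2\leq8/R$. So Lemma~\ref{lem:slices} gives
\[
\int\!\!\int_\C\Big(\chi|\nabla v_{g,\lambda}|^2+\frac{|v_{g,\lambda}|^2}{\lambda+\tau^2}\Big)\dd\zeta\dd\Sigma\leq\int\Big(2\delta|\nabla^Tv|^2+\frac{8|v|^2}R\Big)\leq24\,\cD[v].
\]
Apply Proposition~\ref{prop:planar} to the slices with $\lambda\geq\lambda_0$, and $\cE_0\geq0$ to the others. This yields
\begin{equation}\label{a4}
\cS[v]+\frac1{12}\cD[v]\geq\int_{\{\lambda\geq\lambda_0\}}J\Big(\frac12\,\frac{K\chi}{1+K\chi}\,\tPi^2+\frac K\lambda\mathbf 1_{\{\tau<K\}}|v|^2\Big).
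\end{equation}

By \eqref{w3}, $R/\lambda$ is a continuous function of $h\in(0,1]$ which equals $1$ at $h=1$. Hence there is $R_0$, depending only on $n$, such that the following hold where $R\geq R_0$.
\begin{itemize}
\item If $t<L$, then $\delta\leq4L^2/R$ is so small that $\lambda\geq R/2\geq\lambda_0$, $\tau<2L\leq K$ and $J\geq1/2$. In particular, $JK/\lambda\geq C_1/R\geq C_1W$.
\item If $\lambda<\lambda_0$, then $h$ is so small that $J\leq1/2\leq1/(1+\delta)$.
\end{itemize}
Combining these facts with \eqref{a1}--\eqref{a4}, we arrive at
\[
\cE[v]\geq\frac16\cD[v]-\int_{\{R<R_0\}}\Big(C_1W|v|^2+\frac12J\tPi^2\Big).
\]
The last integral is bounded independently of $v$, since $|v|\leq2$, $|\tPi|\leq8$, $J\leq C$ and $W\leq|z|^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $u_j$ minimize $E[\,\cdot\,;B_j]$ with boundary values $H$. Then $|u_j|\leq1$. Extend $v_j:=u_j-H$ by zero. Since $\cE[v_j]\leq0$, Proposition~\ref{prop:almost} gives $\cD[v_j]\leq6C_n$. By elliptic estimates, a subsequence of $u_j$ converges in $C^1_{\mathrm{loc}}$ to an entire minimizer $u$. The difference $v:=u-H$ is globally Lipschitz. Lemma~\ref{lem:hardy} extends to the $v_j$ by density, so Fatou's lemma gives
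\begin{equation}\label{finite}
\int_{\C^n}\delta|\nabla v|^2+\frac{|v|^2}{|z|^2}<\infty .
\end{equation}

Let $\psi\in C_c^\infty(\C^n\setminus\cC)$ be equal to $1$ near a compact set $\mathcal K$. The function $\delta$ is continuous, positive and homogeneous of degree zero on $\C^n\setminus\cC$. So \eqref{finite} implies that $\nabla(\psi(\cdot/L)v)\to0$ in $L^2$ as $L\to\infty$. By the Sobolev inequality, $\psi(\cdot/L)v\to0$ in $L^{2n/(n-1)}$. Since $v$ is Lipschitz, $\sup_{L\mathcal K}|v|\to0$. In view of \eqref{rho}, $u(L\,\cdot)\to P/|P|$ uniformly on $\mathcal K$.

Thus the zeros of $u(L\,\cdot)$ accumulate only on $\cC$. Conversely, arbitrarily close to each point of $\cC$ there is a small two-dimensional disc on whose boundary $P/|P|$ has degree one. For large $L$, this disc contains a zero of $u(L\,\cdot)$. So the zero sets converge to $\cC$.

If $u$ were constant along a vector $\xi\neq0$, then $\cC$ would be invariant under translation by $\R\xi$. This would give $\sum_iz_i\xi_i=0$ for all $z\in\cC$, which is impossible because $\cC$ spans $\C^n$.

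Finally, take $n=4$ and extend $u$ to $\R^8\times\R^{N-8}$ as a function of the first variable. By Fubini's theorem, the extension is an entire minimizer, and it is not planar.
\end{proof}

\begin{remark}
These minimizers have the natural energy growth: for fixed $n$, $E[u;B_L]=O(L^{2n-2}\log L)$. Indeed, the identity $|\nabla u|^2=|u|^2(1-|u|^2)-\frac12\Delta(1-|u|^2)$ bounds the energy by a multiple of $\int_{B_{2L}}(1-|u|^2)$. By \eqref{rho}, $1-|u|^2\leq C\br t^{-2}+Cn/R+2|v|$. The bound then follows from \eqref{measure} and \eqref{finite}.
\end{remark}

\section{Conclusions}

Entire minimizers of the complex Ginzburg-Landau energy need not be planar when $N\geq8$, and in high dimensions their zero set can be exactly a singular cone. Both results come from the inequality \eqref{basic}, which reduces the minimality of the quadric vortex to that of the planar vortex and a Hardy inequality. No symmetry is assumed for the competitors.

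We have not computed $n_0$, and we do not know whether the minimizer in Theorem~\ref{th:2} coincides with $H$ for $4\leq n<n_0$. The Hardy constant $(n-3)^2$ vanishes on $\C^3$, and our argument says nothing about the dimensions $3\leq N\leq7$. It would be interesting to know whether eight is the critical dimension, as it is for the Allen-Cahn energy.

\end{document}
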